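# Degenerate wave equations with coefficients depending on time and space, and local isometric embedding of nonpositively curved surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cauchy problem for $u_{tt}=a(t,x)\Delta u$, with $a\ge0$ real analytic, is $C^\infty$ well posed in every dimension, and we determine exactly which analytic first-order terms may be added. Well-posedness also holds for smooth $a$ with zeros of finite order in $t$. We extend the sharp Gevrey theorem of Colombini, Jannelli and Spagnolo to coefficients depending on $x$. Finally, we show that a smooth surface with nonpositive curvature has a smooth isometric embedding into $\mathbb R^3$ near every point where the curvature vanishes to finite order.

## 1. Introduction

On $S=[0,T]\times\mathbb R^n$ consider
$$Pu:=u_{tt}-\operatorname{div}(A\nabla u)+b\cdot\nabla u+cu=f,\qquad u(0)=u_0,\quad u_t(0)=u_1. \tag{1}$$
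The coefficients $b,c$ may be complex. Throughout, $A(t,x)$ is bounded, real and symmetric, and for some $\lambda\in(0,1]$,
$$A\ge\lambda aI,\qquad a:=\operatorname{tr}A\ge0. \tag{2}$$
This covers every nonnegative scalar multiple of a bounded, uniformly positive matrix. When $n=1$ it covers every $A\ge0$.

We call (1) *$C^\infty$ well posed* if all smooth data admit a solution in $C^\infty(S)$, and smooth solutions are unique on each strip $[0,T']\times\mathbb R^n$, $T'\le T$.

### Previous results

**Smooth solutions.** Oleinik [O] proved well-posedness under a one-sided condition on $A_t$. Well-posedness can fail for smooth $a(t)\ge0$ with a zero of infinite order [CS].

For $n=1$ and analytic coefficients, Nishitani proved well-posedness of $u_{tt}=au_{xx}$ [N1] and characterized the admissible $b$ [N3]. For $n=1$, smooth $a$ with zeros of finite order in $t$ was treated in [CNOP], assuming that a discriminant also vanishes to finite order. The results in [D2, HHL2, Han, HL] require additional structure or degeneracy of low degree.

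For $n\ge2$ some condition like (2) is needed. The Cauchy problem for
$$\partial_t^2-(\partial_1+t\partial_2)^2-x_1^2(1+x_1)\partial_2^2$$
is not locally solvable in Gevrey classes of order $s>5$. This is the Bernardi–Nishitani example [N5, Proposition 2.2] after a change of variables.

**Gevrey solutions.** If $A=A(t)\in C^\kappa$ and $b=0$, the problem is well posed in the Gevrey class of order $s<1+\kappa/2$, and it can be ill posed for $s>1+\kappa/2$ [CJS]. With dependence on $x$, this range was known for $\kappa\le2$ [N2, D1]. For $n=1$, a limited range beyond $s=2$ was reached in [N4], sums of powers were treated in [CN1], and the full range was obtained for products $a_1(t)a_2(x)$ in [CN2].

**Isometric embedding.** Lin obtained local embeddings of surfaces into $\mathbb R^3$, of any finite smoothness, when the curvature $K$ is nonnegative or changes sign cleanly [L1, L2]. For $K\le0$, Han, Hong and Lin [HHL1] obtained smooth embeddings under an additional nondegeneracy hypothesis on $\nabla K$. Embeddings of finite smoothness are known when the Hessian of $K$ is nonzero [K2], and when $K$ vanishes to finite order on one curve [K1] or on two transversal curves [HK]. A recent preprint [OA] gives a smooth metric, Euclidean to infinite order at a point, with no smooth local isometric immersion.

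### New results

Below, $J$ denotes a closed subinterval of $[0,T]$. Our Levi condition is that for each closed ball $Z\subset\mathbb R^n$ there is $C$ with
$$\int_J|b(t,x)|\,dt\le C\max_{t\in J}\sqrt{a(t,x)}\qquad\text{for all }J\text{ and all }x\in Z. \tag{L}$$
It holds if $|b|\le C\sqrt a$ locally. By (5) below, it therefore holds for $\partial_t^2-\sum A_{ij}\partial_i\partial_j$.

**Theorem 1.** *Let $A,b$ be real analytic near $S$, and let $c$ be smooth. Then (1) is $C^\infty$ well posed if and only if (L) holds.*

**Theorem 2.** *Let $A,b,c$ be smooth. If (L) holds and no function $a(\cdot,x)$ has a zero of infinite order, then (1) is $C^\infty$ well posed.*

In both cases the loss of derivatives is locally finite. A smooth term $b_0u_t$ may be added: it is removed by conjugating with $\exp(-\frac12\int_0^tb_0)$, which changes $b$ only by $O(a)$.

For the next theorem let $M_p=p!L_p$, where $L_0=1\le L_1$, the sequence $L_p$ is logarithmically convex, $L_{p+q}\le C^{p+q}L_pL_q$, and $\sum M_{p-1}/M_p<\infty$. Let $\mathcal E^M$ consist of the functions satisfying $|\partial_x^\alpha g|\le C_Z^{|\alpha|+1}M_{|\alpha|}$ on each ball $Z$. We write $C^i([0,T];\mathcal E^M)$ for the elements of $C^i([0,T];C^\infty)$ whose time derivatives up to order $i$ satisfy such bounds uniformly in $t$.

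Let $\mu$ be a concave increasing modulus of continuity on $[0,\infty)$ with $\mu(1)=1$. Fix an integer $k\ge1$ and put $\varpi(h)=h^k\mu(h)$.

**Theorem 3.** *Let $A,b,c\in C([0,T];\mathcal E^M)$ and $A\in C^1([0,T];C^\infty)$. Suppose that, locally uniformly in $x$,*
$$|\partial_t^kA(t,x)-\partial_t^kA(t',x)|\le C\mu(|t-t'|),\qquad \int_J|b|\,dt\le C\Big(\max_J\sqrt a+\sqrt{\varpi(|J|)}\Big), \tag{3}$$
*and that*
$$\varpi(1/p)\,L_p^{2/p}\to0\qquad(p\to\infty). \tag{4}$$
*Then for $u_0,u_1\in\mathcal E^M$ and $f\in C([0,T];\mathcal E^M)$, problem (1) has a unique solution in $C^2([0,T];\mathcal E^M)$.*

For $M_p=p!^s$ and $\varpi(h)=h^\kappa$, condition (4) is the sharp range $s<1+\kappa/2$. If $A$ is smooth in $t$ and (L) holds, every $s>1$ is allowed.

**Theorem 4.** *Let $g$ be a smooth Riemannian metric near $0\in\mathbb R^2$. Suppose its Gauss curvature satisfies $K\le0$ and does not vanish to infinite order at $0$. Then a neighborhood of $0$ has a $C^\infty$ isometric embedding into $\mathbb R^3$.*

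Nothing is assumed about the zero set of $K$ or of its derivatives.

### Method

Our argument resembles the scheme that Cicognani and Lorenz [CL] use for strictly hyperbolic equations, which descends from [CDS, CJS]. One regularizes the operator at a scale tied to the frequency, absorbs the error in an exponential weight, and compares the loss with the spatial weight sequence. Theorem 3 follows their formulation by moduli of continuity and weight sequences, and condition (4) is the counterpart of their condition $\omega=o(\eta)$.

We regularize $A$ to $A+\varepsilon I$. The natural weight $\int_0^t|a_t|/(a+\varepsilon)$ is then too irregular in $x$, an obstacle pointed out in [CN2]. We replace it by its supremum over causal curves and bound that supremum combinatorially (Lemma 5). We then remove $\varepsilon$ by differentiating the solution with respect to it. This works because the loss is paid only once, however many derivatives are taken.

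We use two standard facts from real analytic geometry [DM]. In a globally subanalytic family of sets, the number of connected components is bounded. A globally subanalytic function of $\sigma>0$ either vanishes near $0$ or is asymptotic there to a nonzero multiple of a power of $\sigma$.

We also use the interpolation inequality on a fixed cube:
$$\|g\|_{C^p}\le C_p\big(\|g\|_\infty+\|\nabla^pg\|_\infty\big). \tag{I}$$

## 2. Oscillation along causal curves

Until §4.3 all functions are periodic in $x$, with $A\in C^1([0,T];C^\infty)$ and $b,c\in C([0,T];C^\infty)$. Let $W_i\ge1$ bound all $x$-derivatives of $A,b,c$ of order at most $i$. For $0<\varepsilon\le1$ put
$$r=\sqrt{a+\varepsilon},\qquad A_\varepsilon=A+\varepsilon I,\qquad q=\lambda^{-1}\Big(\frac{|A_t|}{r^2}+\frac{|b|}{r}\Big).$$
Then $\lambda r^2I\le A_\varepsilon\le r^2I$. Glaeser's inequality states that $|\nabla g|^2\le2g\|\nabla^2g\|_\infty$ for $g\ge0$. Applied to $A\xi\cdot\xi$, it gives
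$$|\nabla_xA|\le C\sqrt a,\qquad |\nabla_xr|\le\Lambda, \tag{5}$$
with $\Lambda\ge1$ independent of $\varepsilon$.

A Lipschitz curve $x(t)$ is *causal* if $|\dot x|\le r(t,x(t))$ almost everywhere. Define
$$\Phi(\varepsilon)=\sup_{\text{causal curves}}\int_0^Tq(t,x(t))\,dt.$$

Let $\rho>0$. Call $J=[t',t'']$ a *bump at $x$* if
$$\max_Ja(\cdot,x)\ge2\max\{a(t',x),a(t'',x)\}+\rho^2.$$
A closed interval $I$ is *$\rho$-admissible*, with constant $N\in\mathbb N$, if for every $x$:

1. $I$ does not contain $N$ bumps at $x$ with disjoint interiors;
2. $\int_J|A_t(t,x)|\,dt\le N(\rho^2+\max_Ja(\cdot,x))$ for all $J\subset I$;
3. $\int_J|b(t,x)|\,dt\le N(\rho+\max_J\sqrt{a(\cdot,x)})$ for all $J\subset I$.

These conditions involve only lines $x=\text{const}$. They pass to subintervals. They also persist when $A,b$ are replaced by $\chi^2A,\chi b$, where $0\le\chi(x)\le1$.

**Lemma 5.** *Let $I$ be $\rho$-admissible, let $x(t)$ be causal, and put $R(t)=r(t,x(t))$. Then*
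$$\int_{\{t\in I:\ \rho/2\le R(t)\le\rho\}}q(t,x(t))\,dt\le C,$$
*where $C$ depends only on $n,T,\lambda,N,W_2$ and $\|\nabla_x^2A_t\|_\infty$.*

*Proof.* By subdividing, assume $|I|\le1/(4\Lambda)$.

*Step 1: the set $\{R\le\rho\}$ meets fewer than $2^N$ components of $\{t\in I:R<4\rho\}$.*

Otherwise choose $t_1<\dots<t_{2^N}$ in distinct components, with $R(t_i)\le\rho$. Each gap $J_i=[t_i,t_{i+1}]$ has height $H_i:=\max_{J_i}R\ge4\rho$. Say that $J_i$ is *visible* from $t_p$ if $R\le H_i$ on the convex hull of $J_i\cup\{t_p\}$.

Among any $2^d$ consecutive points, there is one from which at least $d$ of the gaps between those points are visible. This is trivial for $d=0$. For $d\ge1$, a highest gap is visible from all the points. One side of that gap contains $2^{d-1}$ consecutive points, and induction supplies $d-1$ further gaps.

Thus $N$ gaps are visible from some $t_p$. Put $y=x(t_p)$. On a visible gap $J_i$, causality gives $|x(t)-y|\le|I|H_i$. Hence, by (5),
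$$|r(t,y)-R(t)|\le H_i/4\qquad(t\in J_i).$$
So $r(\cdot,y)\le H_i/2$ at both endpoints of $J_i$, while $\max_{J_i}r(\cdot,y)\ge3H_i/4$. Therefore
$$\max_{J_i}a(\cdot,y)-2\max\{a(t_i,y),a(t_{i+1},y)\}\ge H_i^2/16+\varepsilon\ge\rho^2.$$
This gives $N$ bumps at $y$, contradicting condition 1.

*Step 2: the integral over one component.*

Let $J$ be the closure of one of these components, and let $y$ be a point of $x(J)$. Then $|x(t)-y|\le4\rho|I|\le\rho$ on $J$. Put $y_0=y$ and $y_i=y+\rho e_i$ for $1\le i\le n$. By (5), $a(t,y_i)\le C\rho^2$ on $J$.

For $|z-y|\le\rho$, Taylor's formula gives
$$|g(z)|\le C\sum_{i=0}^n|g(y_i)|+C\rho^2\|\nabla^2g\|_\infty .$$
Apply this to $g=A_t(t,\cdot)$, and use $|b(t,x(t))|\le|b(t,y)|+C\rho$. Conditions 2 and 3 yield
$$\int_J|A_t(t,x(t))|\,dt\le C\rho^2,\qquad\int_J|b(t,x(t))|\,dt\le C\rho.$$
The integral of $q$ over $J\cap\{R\ge\rho/2\}$ is thus bounded. Now sum over the components. ∎

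Put $\rho_m=2^m\sqrt\varepsilon$. The intervals $[\rho_m/2,\rho_m]$ with $1\le m\le C\log(2/\varepsilon)$ cover the range of $r$. If $[0,T]$ is a union of $n_m$ intervals that are $\rho_m$-admissible, with a common constant $N$, then Lemma 5 gives
$$\Phi(\varepsilon)\le C\sum_{1\le m\le C\log(2/\varepsilon)}n_m. \tag{6}$$

To *localize* (1), take $\chi\in C_0^\infty(\mathbb R^n)$ with $0\le\chi\le1$. Multiply $A$ by $\chi^2$, multiply $b,c$ and the data by $\chi$, and extend periodically with a large period. For Theorem 3 take $\chi\in\mathcal E^M$, which the Denjoy–Carleman theorem permits.

**Lemma 6.** *For the localized operator:*

(a) *Under (L) and the hypotheses of Theorem 1 or 2, $\Phi(\varepsilon)\le C\log(2/\varepsilon)$.*

(b) *Under the hypotheses of Theorem 3, $\Phi(\varepsilon)\le Cl$ whenever $l\ge1$ and $\varpi(1/l)\le\varepsilon\le1$.*

*Proof.* It suffices to check admissibility for the original coefficients, with $x$ in a ball $Z\supset\operatorname{supp}\chi$. In (a), condition 3 follows from (L).

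*Analytic case.* Let $g$ be $a$ or an entry of $A$. The number of components of $\{t\in[0,T]:g_t(t,x)=0\}$ is bounded for $x\in Z$. So $g(\cdot,x)$ has a bounded number of intervals of monotonicity. This gives condition 1, because $a$ is not monotone on a bump. It gives condition 2, because $|g|\le a$. Thus $n_m=1$ in (6).

*Finite-order case.* Each point of $[0,T]\times Z$ has a neighborhood on which either $\sup a<2\inf a$, or $|\partial_t^pa|\ge c_0>0$ for some $p\ge1$. Choose a finite subcover. Partition $[0,T]$ into intervals $I$ so short that each $I\times\{x\}$ lies in a member of the cover.

In the first alternative, conditions 1 and 2 are clear. In the second, $a_t(\cdot,x)$ has at most $p-1$ zeros in $I$, which gives condition 1. The $p$-th finite difference with step $|J|/p$ shows that $c_0(|J|/p)^p\le2^p\max_Ja$. By (I), rescaled to $J$,
$$|J|\max_J|A_t|\le C\big(\max_J|A|+|J|^p\big)\le C\max_Ja.$$
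This is condition 2. So $n_m$ is bounded, and (a) follows.

*Proof of (b).* On an interval $I$ of length at most $h$, let $\tilde A$ be the Taylor polynomial of $A$ in $t$, of degree $k$, at an endpoint. For some $C_1\ge1$,
$$|A-\tilde A|+|a-\operatorname{tr}\tilde A|+h|A_t-\tilde A_t|\le C_1\varpi(h)/3.$$
Suppose $C_1\varpi(h)\le\rho^2$. On each bump, $\operatorname{tr}\tilde A$ exceeds both its endpoint values somewhere, so there are at most $k-1$ bumps with disjoint interiors. The entries of $\tilde A$ have at most $k$ intervals of monotonicity, which gives condition 2. Condition 3 follows from (3). Hence $I$ is $\rho$-admissible.

We have $\varpi(\theta h)\le\theta^{k+1}\varpi(h)$ for $\theta\ge1$, and $\varpi(\theta h)\le\theta\varpi(h)$ for $\theta\le1$. So for $\rho=\rho_m$ we may take $h=4^{m/(k+1)}/(C_1l)$. This gives $n_m\le1+Cl\,4^{-m/(k+1)}$. Since $\varepsilon\ge l^{-k-1}$, (6) proves (b). ∎

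## 3. The weighted energy

**Lemma 7.** *There is a Lipschitz function $\phi=\phi_\varepsilon(t,x)$ with*
$$0\le\phi\le\Phi(\varepsilon)+T,\qquad \phi_t-r|\nabla\phi|\ge q\quad\text{a.e.}$$

*Proof.* Choose a smooth $\tilde q$ with $q\le\tilde q\le q+1$. Put
$$\phi(t,x)=\sup_w\int_0^t\tilde q(\tau,y(\tau))\,d\tau,\qquad\text{where}\quad\dot y=r(\tau,y)w(\tau),\quad y(t)=x,$$
and $w$ ranges over measurable functions with $|w|\le1$. These curves are causal, which gives the bounds on $\phi$. By Gronwall's inequality the integral is Lipschitz in $(t,x)$ uniformly in $w$, so $\phi$ is Lipschitz.

Extend the curves past time $t$ with a constant control $w$. At each point of differentiability this gives $\phi_t+rw\cdot\nabla\phi\ge\tilde q$. Minimize over $|w|\le1$. ∎

Write $\|g\|_\phi^2=\int e^{-\phi}|g|^2dx$, the integral being over a period. Then
$$\|g\|_\phi\le\|g\|_{L^2}\le Ce^{\Phi(\varepsilon)/2}\|g\|_\phi. \tag{7}$$
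Let $P_\varepsilon=P-\varepsilon\Delta$. For $u\in C^2([0,T];C^\infty)$ define
$$e_j[v]=|v_t|^2+A_\varepsilon\nabla v\cdot\nabla\bar v+(j+1)^2|v|^2,$$
$$E_j=\max_{|\alpha|=j}\Big(\int e^{-\phi}e_j[\partial_x^\alpha u]\,dx\Big)^{1/2},\qquad F_j=\max_{|\alpha|=j}\|\partial_x^\alpha P_\varepsilon u\|_\phi .$$

**Lemma 8.** *With $C$ independent of $j$ and $\varepsilon$,*
$$E_j(t)\le E_j(0)+\int_0^t\Big(F_j+C(j+1)\sum_{i=0}^j\binom jiW_{i+2}E_{j-i}\Big)d\tau. \tag{8}$$

*Proof.* Put $v=\partial^\alpha u$, $e=e_j[v]$ and $g=v_{tt}-\operatorname{div}(A_\varepsilon\nabla v)+b\cdot\nabla v$. Then
$$\begin{aligned}e_t-2\operatorname{Re}\operatorname{div}(\bar v_tA_\varepsilon\nabla v)&=A_t\nabla v\cdot\nabla\bar v+2\operatorname{Re}\bar v_t\big(g-b\cdot\nabla v+(j+1)^2v\big)\\&\le(q+j+1)e+2|v_t||g|.\end{aligned}$$
Also $2|v_tA_\varepsilon\nabla v|\le re$. Multiply by $e^{-\phi}$, integrate by parts and use Lemma 7. For $E^2=\int e^{-\phi}e\,dx$ we obtain
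$$(E^2)'\le(j+1)E^2+2E\|g\|_\phi.$$

It remains to estimate
$$g=\partial^\alpha P_\varepsilon u-\partial^\alpha(cu)+\sum_{0<\beta\le\alpha}\binom\alpha\beta\Big[\operatorname{div}(\partial^\beta A\,\nabla\partial^{\alpha-\beta}u)-\partial^\beta b\cdot\nabla\partial^{\alpha-\beta}u\Big].$$
We use $\sum_{|\beta|=i}\binom\alpha\beta=\binom ji$. There are four kinds of terms.

- Terms $\partial^\beta A\,\nabla^2\partial^{\alpha-\beta}u$ with $|\beta|=1$ contribute at most $CjE_j$, by (5).
- The same terms with $|\beta|=i+2$ contribute at most $C\binom j{i+2}W_{i+2}E_{j-i}/(j-i+1)$.
- Terms containing $\nabla\partial^\beta A$ or $\partial^\beta b$, with $|\beta|=i+1$, contribute at most $C\binom j{i+1}W_{i+2}E_{j-i}/(j-i+1)$.
- The term $\partial^\alpha(cu)$ contributes at most $\sum_i\binom jiW_iE_{j-i}$.

Finally, $\binom j{i+2}\le j(j-i+1)\binom ji$ and $\binom j{i+1}\le(j-i+1)\binom ji$. ∎

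## 4. Removing the regularization

The operator $P_\varepsilon$ is strictly hyperbolic, with principal coefficients $C^1$ in time. By the classical theory, $P_\varepsilon u_\varepsilon=f$ with data $u_0,u_1$ has a unique solution in $C^2([0,T];C^\infty)$, with estimates locally uniform in $\varepsilon>0$.

Iterating the identity $P_{\varepsilon'}(u_{\varepsilon'}-u_\varepsilon)=(\varepsilon'-\varepsilon)\Delta u_\varepsilon$ shows that $u_\varepsilon$ is smooth in $\varepsilon\in(0,1]$. The functions $u_\varepsilon^{[l]}=\partial_\varepsilon^lu_\varepsilon/l!$ satisfy
$$P_\varepsilon u_\varepsilon^{[l]}=\Delta u_\varepsilon^{[l-1]}\qquad(l\ge1),$$
with zero Cauchy data. Let $E_{j,l}$ be the energies of $u^{[l]}_\varepsilon$. They satisfy (8), and for $l\ge1$,
$$F_j\le nE_{j+2,l-1}/(j+3). \tag{9}$$
The weight $\phi_\varepsilon$ is the same for all $j$ and $l$.

### 4.1. Smooth solutions

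Assume $\Phi(\varepsilon)\le C\log(2/\varepsilon)$. Fix an integer $d$ with $e^{\Phi(\varepsilon)/2}\le C\varepsilon^{-d}$. Put
$$\mathcal X_j=C^1([0,T];H^j),\qquad D_j=\|u_0\|_{H^{j+1}}+\|u_1\|_{H^j}+\sup_t\|f\|_{H^j}.$$
Gronwall's inequality, with induction on $l$ and then on $j$, gives $\sup_tE_{j,l}\le C_{j,l}D_{j+2l}$. By (7),
$$\|u_\varepsilon^{[l]}\|_{\mathcal X_j}\le C_{j,l}\,\varepsilon^{-d}D_{j+2l},$$
where $d$ does not depend on $j$ or $l$. Taylor's formula reads
$$u_\varepsilon=\sum_{l=0}^d(\varepsilon-1)^l\,u_\sigma^{[l]}\big|_{\sigma=1}+(d+1)\int_1^\varepsilon(\varepsilon-\sigma)^du_\sigma^{[d+1]}\,d\sigma. \tag{10}$$
In the integral $|\varepsilon-\sigma|\le\sigma$, so the integrand is bounded in $\mathcal X_j$. By dominated convergence, $u_\varepsilon$ converges in every $\mathcal X_j$ as $\varepsilon\to0$. The limit solves (1) and satisfies
$$\|u\|_{\mathcal X_j}\le C_jD_{j+2d+2}.$$
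If the coefficients and $f$ are smooth in $t$, the equation shows that $u$ is too.

### 4.2. Solutions in $\mathcal E^M$

Consider a localized problem from Theorem 3. Put
$$Y_{j,l}(t)=C_0\,j!\,L_{j+2l}\,(Qe^{\gamma t})^{j+2l+1}.$$
Choose $C_0$ and $Q$, independent of $\varepsilon$, so that $\Sigma:=\sum_iW_{i+2}/(M_iQ^i)$ is finite, and so that $Y_{j,0}(0)$ bounds both $E_{j,0}(0)$ and $\sup_t\|\partial^\alpha f\|_{L^2}$ for $|\alpha|=j$.

Logarithmic convexity gives $L_iL_p\le L_{i+p}$. Hence
$$\binom jiY_{j-i,l}\le\frac{Y_{j,l}}{M_iQ^i},\qquad\frac{Y_{j+2,l-1}}{j+3}\le(j+1)Y_{j,l}.$$
With $Y$ in place of $E$ in (8) and (9), the integrand is at most $(n+C\Sigma)(j+1)Y_{j,l}$. This is at most $Y_{j,l}'$ if $\gamma=n+C\Sigma$. Induction and Gronwall's inequality give $E_{j,l}\le Y_{j,l}$ on $[0,T]$.

Fix $|\alpha|=j$ and let $U(\varepsilon)=\partial^\alpha u_\varepsilon\in\mathcal X_0$. We now tie the scale of regularization to the order of differentiation by setting $\varepsilon_l=\varpi(1/l)$. Lemma 6(b), (7) and $L_{j+2l}\le C^{j+l}L_jL_l^2$ give
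$$m_l:=\sup_{\varepsilon_l\le\varepsilon\le1}\|U^{(l)}(\varepsilon)\|\le C^{j+l+1}M_j\,l!\,L_l^2\qquad(l\ge1).$$
For every $\varepsilon\in(0,1]$,
$$\|U^{(l)}(\varepsilon)\|\le m_l+\int_{\{\varepsilon<\sigma<\varepsilon_l\}}\|U^{(l+1)}(\sigma)\|\,d\sigma.$$
Iterate this from $l=1$, as in the Abel–Goncharov expansion. The iteration stops once $\varepsilon_l\le\varepsilon$. The simplex $0<\sigma_1<\dots<\sigma_l<\varepsilon_l$ has volume $\varepsilon_l^l/l!$, so
$$\|U'(\varepsilon)\|\le m_1+\sum_{l\ge1}m_{l+1}\frac{\varepsilon_l^l}{l!}\le C^{j+1}M_j\Big(1+\sum_{l\ge1}\big(C\varepsilon_lL_l^{2/l}\big)^l\Big).$$
The series converges by (4). Also $\|U(1)\|\le C^{j+1}M_j$. So $U(\varepsilon)$ converges as $\varepsilon\to0$, and the limit has norm at most $C^{j+1}M_j$. By Sobolev's inequality and the equation, $\lim u_\varepsilon$ is a solution in $C^2([0,T];\mathcal E^M)$.

### 4.3. Uniqueness and passage to $\mathbb R^n$

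Put $V=1+\sup\sqrt a$ and $\Gamma=\{0\le t\le T',\ |x|<R-Vt\}$. Localize with $\chi=1$ on $\{|x|\le R\}$. The results above give a solution of (1) in $\Gamma$.

The transpose $P^{\mathsf t}$ has coefficients $A,-b,c-\operatorname{div}b$. After time reversal it satisfies the same hypotheses as $P$. Let $\varphi$ be a test function in the interior of $\Gamma$, of class $\mathcal E^M$ in $x$ in the case of Theorem 3. Solve the localized equation $P^{\mathsf t}w=\varphi$ with zero data at $t=T$.

The approximations $w_\varepsilon$ propagate with speed at most $V$. So $w$ vanishes near the top and the lateral boundary of $\Gamma$. If $u\in C^2(\Gamma)$ has zero Cauchy data and $Pu=0$, then
$$\int_\Gamma u\varphi=\int_\Gamma wPu=0.$$
Thus $u=0$ in $\Gamma$. The solutions for different $R$ therefore agree where both are defined, and we let $R\to\infty$. This proves Theorems 2 and 3, and sufficiency in Theorem 1. ∎

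## 5. Necessity of the Levi condition

We use asymptotic solutions, in the spirit of Ivrii and Petkov [IP]. Suppose that $A,b$ are analytic, that (1) is well posed, and that (L) fails on a ball $Z$.

**An a priori estimate.** By the closed graph theorem, the solution with zero Cauchy data depends continuously on $f\in C^\infty(S)$. Hence there are $C,m$, independent of $T'$, such that
$$\sup_{[0,T']\times Z}|u|\le C\|Pu\|_{C^m([0,T']\times\mathbb R^n)} \tag{11}$$
for all smooth $u$ that have bounded support and vanish near $t=0$. To see this, extend $Pu$ by zero to $t<0$, extend it past $T'$ by Seeley's extension operator, and use uniqueness on $[0,T']$.

**Choice of scales.** For an interval $J$ and $x\in Z$ put
$$F=|J|\max_J|b(\cdot,x)|,\qquad G=\max_J\sqrt{a(\cdot,x)}.$$
No inequality $F\le CG$ holds. The function $\vartheta(\sigma)=\min\{G:F\ge\sigma\}$, for $0<\sigma\le\max F$, is nondecreasing and globally subanalytic. If it were asymptotic to a positive multiple of $\sigma^p$ with $p\le1$, we would have $G\ge\vartheta(F)\ge F/C$ whenever $F>0$. So there is $\delta>0$ with $\vartheta(\sigma)\le\sigma^{1+4\delta}$ for all small $\sigma$.

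After shrinking the minimizing interval, we obtain $J$, $t_*\in J$ and $x_*\in Z$ with
$$\beta:=|b(t_*,x_*)|=\max_J|b(\cdot,x_*)|,\qquad|J|\beta=\sigma,\qquad\max_J\sqrt{a(\cdot,x_*)}\le\sigma^{1+4\delta}.$$
In particular $\sigma/T\le\beta\le C$.

Choose intervals $t_*\in J''\subset J'\subset J$ with $|J'|=\sigma^\delta|J|$ and $h:=|J''|=\sigma^{2\delta}|J|$. By (I) with $p\ge1/\delta$,
$$|J'|\max_{J'}|b_t(\cdot,x_*)|\le C(\beta+|J'|^p)\le C\beta.$$
Hence $|b(t,x_*)-b(t_*,x_*)|\le C\sigma^\delta\beta$ on $J''$.

Write $J''=[t_0,t_0+h]$ and substitute $t=t_0+h\tau$, $x=x_*+h^2\beta y$, with $(\tau,y)\in[0,1]\times[-1,1]^n$. Then
$$h^2P=\partial_\tau^2-\operatorname{div}_y(\hat A\nabla_y)+\hat b\cdot\nabla_y+h^2c,\qquad\hat A=A/(h\beta)^2,\quad\hat b=b/\beta.$$
Put $b_*=b(t_*,x_*)/\beta$, a unit vector. Since $h\beta=\sigma^{1+2\delta}$ and $\sqrt a$ is locally Lipschitz in $x$,
$$|\hat A|^{1/2}\le\sigma^{2\delta}+Ch,\qquad|\hat b-b_*|\le C\sigma^\delta+Ch^2.$$
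The derivatives of $\hat A$ and $\hat b$ of order $p$ are $O(\sigma^{2\delta p-2-4\delta})$. Applying (I) with $p$ large, we conclude that
$$h^2P=\partial_\tau^2+b_*\cdot\nabla_y+\sigma^\delta\mathcal S.$$
Here $\mathcal S$ has order at most two, and its coefficients are bounded in $C^\infty$ uniformly in $\sigma$.

**A growing solution.** Choose $\eta\in\{\pm e_1,\dots,\pm e_n\}$ with $|b_*\cdot\eta|\ge n^{-1/2}$ and $\operatorname{Re}(-ib_*\cdot\eta)\ge0$. The principal square root $\zeta$ of $-ib_*\cdot\eta$ satisfies $\operatorname{Re}\zeta\ge c_0>0$, with $c_0$ depending only on $n$. Put
$$\omega=\sigma^{-\delta/4},\qquad\psi=\omega\zeta(\tau-1)+i\omega^2\eta\cdot y.$$
Since $\sigma^\delta\omega^4=1$, we have $e^{-\psi}h^2Pe^\psi=2\omega\zeta\partial_\tau+\mathcal R$, where $\mathcal R$ has coefficients bounded in $C^\infty$.

Take $v_0\in C_0^\infty((-1,1)^n)$ with $v_0(0)=1$, and define
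$$v_{j+1}=-\frac1{2\zeta}\int_1^\tau\mathcal Rv_j\,d\tau',\qquad v=\sum_{j=0}^N\omega^{-j}v_j.$$
Then $(2\omega\zeta\partial_\tau+\mathcal R)v=\omega^{-N}\mathcal Rv_N$.

Let $\theta(\tau)$ vanish near $0$ and equal $1$ for $\tau\ge1/2$. Put $u=\theta e^\psi v$, extended by zero, and $T'=t_0+h$. Then $u(T',x_*)=1$. Both $h$ and $h^2\beta$ are bounded below by fixed powers of $\sigma$, so
$$\|Pu\|_{C^m}\le C_N\sigma^{-m'}\big(\omega^{-N}+e^{-c_0\omega/2}\big),$$
with $m'$ independent of $N$. For $N$ large and $\sigma\to0$ this contradicts (11). Theorem 1 is proved. ∎

## 6. Proof of Theorem 4

The case $K(0)<0$ is classical, so let $K$ vanish at $0$ to order $p\ge1$. Choose a direction on which the leading Taylor form of $K$ is nonzero. In Fermi coordinates along the geodesic in that direction,
$$g=B(t,x)^2dt^2+dx^2,\qquad K=-B_{xx}/B,\qquad\partial_t^pK(0,0)\ne0.$$

### Step 1. The Gauss–Codazzi equations

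We use an analogue of the partial Legendre transform. Seek $X(t,y)$ and $\nu(t,y)$ near the origin, with $X(0,0)=0$ and $X_y\neq0$, such that
$$\partial_t\big(e^\nu B^{-2}X_t\big)+\partial_y\big(e^{-\nu}KB^2X_y\big)=e^\nu B_x/B,\qquad\nu_t=B_t/B. \tag{12}$$
Here $B,B_t,B_x,K$ are evaluated at $(t,X(t,y))$.

Given a solution, use $(t,y)$ as coordinates through $x=X(t,y)$. The forms $\theta_1=B\,dt$ and $\theta_2=dX$ are an orthonormal coframe, with connection form $\omega_{12}=-B_x\,dt$. Put
$$\omega_{13}=e^{-\nu}KB^2X_y\,dt-e^\nu B^{-2}X_t\,dy,\qquad\omega_{23}=e^\nu B^{-1}dy.$$
Direct computation gives
$$\theta_1\wedge\omega_{13}+\theta_2\wedge\omega_{23}=0,\qquad\omega_{13}\wedge\omega_{23}=K\theta_1\wedge\theta_2.$$
The two equations (12) say that $d\omega_{13}=\omega_{12}\wedge\omega_{23}$ and $d\omega_{23}=-\omega_{12}\wedge\omega_{13}$. These are the structure equations of a surface in $\mathbb R^3$. Bonnet's theorem then gives a smooth isometric immersion near $0$, which is locally an embedding. So it suffices to solve (12).

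### Step 2. The nonlinear map

System (12) is equivalent to $X_{tt}=\mathcal F$, $\nu_t=B_t/B$, where
$$\mathcal F=-e^{-\nu}B^2\partial_y\big(e^{-\nu}KB^2X_y\big)+BB_x+X_t(B_t+2B_xX_t)/B.$$
These equations determine a formal power series solution with $X=y$ and $X_t=\nu=0$ at $t=0$. By Borel's lemma there are smooth $\bar X,\bar\nu$ with this Taylor series. They solve the system up to errors that are flat at the origin.

Put $a_0=-e^{-2\nu}B^4K$. Since $\bar X(t,0)=O(t^2)$, we have $\partial_t^pa_0(0,0)\ne0$ when $(X,\nu)=(\bar X,\bar\nu)$.

Let $\Omega=[-T,T]\times(\mathbb R/\mathbb Z)$, with $T$ small, and write $\|\cdot\|_j$ for $C^j$ norms. Let $0\le\chi(y)\le1$ be smooth, supported in $|y|<T$, and equal to $1$ near $0$. For $U=(u,w)\in C^\infty(\Omega;\mathbb R^2)$ with $\|U\|_{p+4}<\delta$, put $X=\bar X+u$ and $\nu=\bar\nu+w$ on $|y|\le T$, and define
$$\mathcal P(U)=\Big(u_{tt}+\chi^2(\bar X_{tt}-\mathcal F),\ \ w_t+\chi^2(\bar\nu_t-B_t/B),\ \ (u,u_t,w)|_{t=0}\Big).$$
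Fix $T$ and $\delta$ so small that, for all such $U$ and all $|t|,|y|\le T$,
$$|\partial_t^pa_0|\ge c_0>0,\qquad|K_x|\le C\sqrt{-K}.$$
The second bound is Glaeser's inequality on a compact subset of the region where $K\le0$.

Inverting $D\mathcal P(U)$ means solving a system
$$v_{tt}-(av_y)_y+bv_y+cv=f_1+b_0v_t+b_1z_y+c_1z,\qquad z_t=c_2v+f_2, \tag{13}$$
with $(v,v_t,z)$ prescribed at $t=0$. Here $a=\chi^2a_0$, and the other coefficients are smooth functions of $t,y$ and the derivatives of $U$ of order at most two.

In $\mathcal F$, the quantities $X_y$ and $\nu_y$ occur only multiplied by $K$ or $K_x$. Together with (5), this gives
$$|b|+|b_1|\le|a_y|+C\chi^2(|K|+|K_x|)\le C\sqrt a. \tag{14}$$

### Step 3. Tame inversion

We work on $[0,T]$; the interval $[-T,0]$ is handled by time reversal. By (14) and the finite-order case of Lemma 6, $[0,T]$ is $\rho$-admissible for every $\rho$, uniformly in $U$. So $e^{\Phi(\varepsilon)/2}\le C\varepsilon^{-d}$, with $C$ and $d$ independent of $U$.

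Add $-\varepsilon v_{yy}$ to the left side of the first equation in (13). Eliminating $z$ gives a strictly hyperbolic equation with a first-order Volterra term. By Picard iteration it has a unique smooth solution. As in §4, this solution is smooth in $\varepsilon>0$.

In the definition of $E_j$, add $r^2|\partial_y^{j+1}z|^2+|\partial_y^jz|^2$ to the energy density of $\partial_y^jv$. The proof of Lemma 8 then needs only the following additions.

- We have $\partial_t(e^{-\phi}r^2)\le0$, because $\phi_t\ge|a_t|/r^2$.
- The new terms of top order are $b_1\partial_y^{j+1}z$ and $rc_2\partial_y^{j+1}v$. Their weighted norms are at most $CE_j$, by (14) and the definition of $E_j$.
- Every other new term, apart from those containing $f_2$, is a coefficient derivative of order at most $i+1$ times a quantity controlled by $E_{j-i}$, for some $0\le i\le j$.

With $\mathcal W_i=1+\|U\|_{i+4}$ we obtain
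$$E_j(t)\le E_j(0)+C_j\int_0^t\Big(\|\partial_y^jf_1\|_\phi+\|f_2\|_{j+1}+\sum_{i\le j}\mathcal W_iE_{j-i}\Big)d\tau. \tag{15}$$

Let $D_i$ now denote the $C^{i+1}$ norm of $f_1,f_2$ and the initial data, and put $\Theta_j=\sum_{i\le j}\mathcal W_iD_{j-i}$. Since $\mathcal W_0$ is bounded, the standard interpolation inequalities give
$$\mathcal W_i\Theta_j\le C_{i,j}\Theta_{i+j},\qquad\Theta_j\le C_j(D_j+\mathcal W_jD_0).$$
For $l\ge1$, the pair $(v^{[l]},z^{[l]})$ solves the regularized system with $f_1=v^{[l-1]}_{yy}$, $f_2=0$ and zero initial data. Induction in (15) gives $\sup_tE_{j,l}\le C_{j,l}\Theta_{j+2l}$. Formula (10) then produces a solution of (13) with
$$\sup_t\big(\|v\|_{H^j}+\|v_t\|_{H^j}+\|z\|_{H^j}\big)\le C_j\Theta_{j+2d+2}.$$

The equations (13) express higher time derivatives through lower ones. In particular, the solutions for $t\ge0$ and $t\le0$ join smoothly. Sobolev's inequality and induction on the number of time derivatives give the tame estimate
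$$\|(v,z)\|_j\le C_j\Theta_{j+2d+3}\le C_j\big(D_{j+2d+3}+\mathcal W_{j+2d+3}D_0\big). \tag{16}$$

For uniqueness, let $(v,z)$ be a smooth solution of (13) with all data zero. It solves the regularized system with $f_1=-\varepsilon v_{yy}$. By (15), the quantities $E_j^*=\sup_t\max_{i\le j}E_i$ satisfy $E_j^*\le C\varepsilon E_{j+2}^*$, with $C$ independent of $\varepsilon$. Each $E_j^*$ is bounded as $\varepsilon\to0$, so $E_0^*=O(\varepsilon^{d+1})$. By (7), $\|(v,z)\|_{L^2}=O(\varepsilon)$. Hence $(v,z)=0$.

### Step 4. Conclusion

We use the Nash–Moser theorem in Hamilton's form [Ham, Theorems II.3.1.1 and III.1.1.1]. It states that a smooth tame map between tame Fréchet spaces is locally invertible if its derivative is invertible throughout an open set and the family of inverses is continuous and tame.

The map $\mathcal P$ is smooth tame, since it consists of nonlinear differential operators and restrictions. The inverses $\mathcal V(U)=D\mathcal P(U)^{-1}$ are tame by (16). They are continuous by (16) and the identity
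$$\mathcal V(U)-\mathcal V(U')=\mathcal V(U)\big(D\mathcal P(U')-D\mathcal P(U)\big)\mathcal V(U').$$
So the image of $\mathcal P$ contains a neighborhood of $\mathcal P(0)=(\bar f_1,\bar f_2,0)$.

The functions $\bar f_1,\bar f_2$ are flat at the origin. They are therefore $C^\infty$ limits of functions vanishing near the origin. Hence there is $U$ with $\mathcal P(U)=(f_1,f_2,0)$, where $f_1=f_2=0$ near the origin. The corresponding $(X,\nu)$ solves (12) near the origin, with $X(0,0)=0$ and $X_y(0,0)=1$. Step 1 completes the proof. ∎
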